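\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cpk}{\mathbb{CP}^2}
\newcommand{\OO}{\mathcal O}
\newcommand{\xst}{\xi_{\rm st}}
\newcommand{\corb}{\chi_{\rm orb}}

\begin{document}

\title{Periodic Reeb flows on the standard five-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a contact form on the standard contact 5-sphere whose Reeb
orbits are all closed is strictly contactomorphic to a rational ellipsoid,
and that every K-contact form on this contact manifold is an ellipsoid. A
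pseudoholomorphic sphere is found in the orbit space by a Riemann--Roch
count, and its complement is identified by gluing in a compactifying divisor.
\end{abstract}
\maketitle

\section{Introduction}

Suppose that $\alpha$ is a contact form on a closed connected manifold $Y$.
The form is called \emph{Besse} if all its Reeb orbits are closed. By a
theorem of Wadsley \cite{Wa} the orbits then have a common period, so the Reeb
flow is a locally free circle action. The basic examples come from the
ellipsoids
\[
E(a_1,\ldots,a_n)=\Big\{z\in\C^n \ :\ \pi\sum a_j|z_j|^2=1\Big\},
\qquad a_j>0,
\]
equipped with the form $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$. The Reeb
flow is $z_j\mapsto e^{2\pi ia_jt}z_j$, and it is Besse exactly when the
ellipsoid is \emph{rational}, that is, when all ratios $a_i/a_j$ are rational.
The underlying contact structure is the standard one, $\xst$. It is natural to
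ask whether $(S^{2n-1},\xst)$ carries any other Besse forms, up to
\emph{strict} contactomorphism (a diffeomorphism matching the contact forms).

On $S^3$ it does not, by the classification of Seifert fibrations; see
\cite{CGM}. In higher dimensions the question has been open even for
boundaries of convex domains, cf.\ \cite{MR}. Ginzburg, G\"urel and
Mazzucchelli \cite{GGM} characterized the convex Besse spheres by the
coincidence of $n$ consecutive Ekeland--Hofer spectral invariants.
Mazzucchelli and Radeschi \cite{MR} showed that these spheres share several
features with ellipsoids; for example, their strata are integral homology
spheres.

In dimension five the answer was known in two special cases. If the action is
free, it follows from the uniqueness theorems of Gromov, McDuff and Taubes for
$\cpk$. If the form is Sasakian, then $Y$ is the link of a weighted
homogeneous threefold singularity, which is a smooth point by a theorem of
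McLean \cite{McL}; see also the work of Li and Zhou \cite{LZ}. In general the
orbit space is only a symplectic orbifold, and its singularities are not known
in advance. Symplectic orbifolds with singularities modelled on those of
weighted projective planes were studied by Chen \cite{Ch1} and by Li and Ning
\cite{LN}. The smooth topology of $S^5$ alone is of little help, since $S^5$
has many nonlinear locally free circle actions \cite{Ko}.

In this paper we answer the question in dimension five, with no convexity or
integrability assumption. The answer comes with a numerical criterion, which
involves the following two integers.

\begin{defn}\label{d:kq}
Let $\alpha$ be a Besse form on an integral homology 5-sphere $Y$, scaled so
that the Reeb flow is an effective action of $S^1=\R/\Z$. We identify $S^1$
with the unit circle in $\C$. Put $X=Y/S^1$, and for $\zeta\in S^1$ let
$X^\zeta\subset X$ be the image of the fixed point set of $\zeta$. The group
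$H^2_{S^1}(Y;\Z)$ is infinite cyclic, generated by the class $e$ of $d\alpha$.
Define $\kappa$ and $q$ by
\[
c_1^{S^1}(\ker\alpha)=\kappa\,e,\qquad q=\sum_{\zeta\in S^1}\chi(X^\zeta).
\]
\end{defn}

Thus $2\kappa$ is the mean index of a generic orbit. For $E(a,b,c)$ with
integer weights and $\gcd(a,b,c)=1$ we have $\kappa=q=a+b+c$. Our first result
reads as follows.

\begin{thm}\label{t:main}
For a Besse contact form $\alpha$ on an integral homology 5-sphere $Y$ the
conditions below are equivalent.
\begin{enumerate}
\item $(Y,\ker\alpha)$ is contactomorphic to $(S^5,\xst)$.
\item $\kappa\geq q$.
\item $(Y,\alpha)$ is strictly contactomorphic to a rational ellipsoid.
\end{enumerate}
\end{thm}

The argument respects symmetries, and so it also reaches flows which are not
periodic.

\begin{defn}
A torus acting on a contact manifold by contactomorphisms is of \emph{Reeb
type} if some vector field in its Lie algebra is everywhere transverse to the
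contact structure. A contact form is \emph{K-contact} if its Reeb flow
preserves a Riemannian metric.
\end{defn}

\begin{thm}\label{t:main2}
Every torus action of Reeb type on $(S^5,\xst)$ is conjugate, by a
contactomorphism, to an action by diagonal unitary matrices. Every K-contact
form on $(S^5,\xst)$ is strictly contactomorphic to an ellipsoid.
\end{thm}

\begin{rems}
{\bf (a)} By Theorem~\ref{t:main}, the inequality $\kappa\leq q$ holds for all
Besse forms on homology 5-spheres, with equality only for ellipsoids. Strict
inequality does occur on $S^5$: the link of $z_0^2+z_1^2+z_2^2+z_3^3=0$ has
$\kappa=5$ and $q=7$.

\noindent {\bf (b)} The theorem applies to the boundary of any star-shaped
domain in $\R^6$ with closed characteristics only. We make no claim about the
symplectomorphism type of the domain itself. The methods are
four-dimensional, and say nothing about spheres of dimension at least seven.
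\end{rems}

The implication $(3)\Rightarrow(1)$ of Theorem~\ref{t:main} is given by radial
projection. The implication $(1)\Rightarrow(2)$ is an instance of the known
invariance of the mean Euler characteristic \cite{GK,KvK}; we include a proof.
The substance of the theorem is $(2)\Rightarrow(3)$. Here we follow the
strategy by which Bhupal and Stipsicz \cite{BS} classified rational homology
disk smoothings of weighted homogeneous surface singularities. A symplectic
4-manifold with very little homology is closed up by a known configuration of
spheres. The closed manifold must then contain pseudoholomorphic curves, and
there is so little room for these that they determine the original piece.

We use this idea twice. First we close up the complement of finitely many
points of $X$ by chains of spheres. The curves so obtained, together with a
count modelled on the characterization of projective space by Kobayashi and
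Ochiai \cite{KO}, produce an embedded orbifold sphere $C\subset X$. Then we
glue a compactifying divisor to a cyclic cover of the rational homology disk
$X\setminus C$, and recognize the result by McDuff's theorem.

Section~\ref{s:prelim} collects the results we quote, describes the orbit
space and sketches the main argument. The sphere $C$ is found in
Section~\ref{s:curve}. Theorem~\ref{t:main} is proved in
Section~\ref{s:besse}, and Theorem~\ref{t:main2} in Section~\ref{s:tori}.

\section{Preliminaries}\label{s:prelim}

\subsection{Symplectic and topological preliminaries}

We need two existence theorems for pseudoholomorphic curves.

\begin{thm}[Gromov \cite{Gr}, McDuff \cite{M}; see {\cite[Section~9.4]{MS}}]
\label{t:GM}
Let $(Z,\omega)$ be a closed connected symplectic 4-manifold with a tame
almost complex structure $J$. Let $S_1,S_2$ be embedded $J$-holomorphic
spheres of square $0$ and of equal area, with $S_1\cdot S_2=1$, and assume that
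$\omega$ is exact on $Z\setminus(S_1\cup S_2)$. Then for $i=1,2$ the
$J$-holomorphic spheres homologous to $S_i$ are the fibres of a smooth
fibration of $Z$. Each fibre of one fibration meets each fibre of the other
once, transversely. \qed
\end{thm}

Exactness enters as follows. By McDuff's theorem $Z$ is a blow-up of a sphere
bundle with fibre $S_1$. A reducible fibre would have a component missing
$S_1\cup S_2$, so there is none. Hence $Z$ is a monotone $S^2\times S^2$, where
Gromov's theorem holds for every tame $J$.

By a \emph{$J$-divisor} we mean a finite, possibly empty, sum of closed
irreducible $J$-holomorphic curves with positive integer coefficients. The next
statement combines Taubes' theorem with the wall crossing formula.

\begin{thm}[Taubes \cite{Ta}, Li--Liu \cite{LL}]\label{t:taubes}
Let $Z$ be a closed symplectic 4-manifold with $b_1=0$, $b_2^+=1$ and canonical
class $K$, and let $J$ be a compatible almost complex structure. Suppose that
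$L\in H^2(Z;\Z)$ satisfies $k=\frac12L\cdot(L-K)\geq0$, and fix $k$ points of
$Z$. Then $L$ or $K-L$ is Poincar\'e dual to a $J$-divisor passing through
these points. \qed
\end{thm}

We also need a consequence of the theory of correction terms. It follows from
their additivity under connected sum, the inequality of
\cite[Theorem~9.6]{OS1} and the formula of \cite[Corollary~1.5]{OS2}.
(Correction terms were applied to rational homology projective planes in
\cite{JPP}.)

\begin{thm}[Ozsv\'ath--Szab\'o]\label{t:os}
Let $R$ be a disjoint union of 4-balls and of linear plumbings of spheres of
squares $\leq-2$. Let $N$ be a compact connected negative definite 4-manifold
with $b_1(N)=0$ and $\partial N=\partial R$. Then every spin$^c$ structure
$\mathfrak s$ on $N$ satisfies
\[
c_1(\mathfrak s)^2+b_2(N)\leq\max_{\mathfrak t}\ c_1(\mathfrak t)^2+b_2(R),
\]
where $\mathfrak t$ runs over the spin$^c$ structures on $R$ which agree with
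$\mathfrak s$ on the boundary. \qed
\end{thm}

Finally we record a form of Moser's argument.

\begin{lem}\label{l:moser}
Let $\alpha_t$ be a path of contact forms with a common Reeb vector field, all
invariant under a torus $T$. There is a $T$-invariant vector field $v_t$,
vanishing wherever $\dot\alpha_t$ does, whose flow (where defined) pulls
$\alpha_t$ back to $\alpha_0$.
\end{lem}
\begin{proof}
Since $\dot\alpha_t$ vanishes on the Reeb field, there is a unique
$v_t\in\ker\alpha_t$ with $\iota_{v_t}d\alpha_t=-\dot\alpha_t$. It satisfies
$\mathcal L_{v_t}\alpha_t+\dot\alpha_t=0$.
\end{proof}

\subsection{The orbit space}

From now on $(Y,\alpha)$ is as in Definition~\ref{d:kq}. We fix a torus $T$
which acts on $Y$, preserves $\alpha$ and contains the Reeb circle. For
Theorem~\ref{t:main} one can take $T=S^1$.

The form $d\alpha$ descends to a symplectic form $\omega$ on the orbifold $X$.
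By the Gysin sequence $X$ has the rational cohomology of $\cpk$. Put
$V=\int_X\omega^2>0$. Let $\OO(d)$ be the orbifold line bundle whose sections
are the functions of weight $d$ on $Y$; its Chern class is $de$.

The \emph{order} $n(x)$ of $x\in X$ is the order of its cyclic isotropy group.
In a Darboux chart this group acts diagonally on $\C^2$. We call $x$
\emph{special} if a generator of the group fixes only the origin. There are
finitely many special points. The remaining points of order $>1$ lie on the
\emph{isotropy curves} $C_1,\ldots,C_s$, which are the 2-dimensional components
of the sets $X^\zeta$. These are embedded symplectic suborbifolds, and they
meet each other only at special points. The nonspecial points of $C_i$ have a
common order $m_i\geq2$. The order of a special point of $C_i$ is a proper
multiple of $m_i$.

\begin{lem}\label{l:smith}
Each $C_i$ is a sphere. Consequently $\chi(X^\zeta)\geq\dim_\C X^\zeta+1$
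whenever $X^\zeta$ is nonempty.
\end{lem}
\begin{proof}
The preimage of $C_i$ in $Y$ is a component of the fixed point set of a
subgroup of some prime order $p$. By Smith theory it is a mod $p$ homology
3-sphere, so $b_1(C_i)=0$. Every component of $X^\zeta$ is therefore a point, a
sphere, or $X$ itself.
\end{proof}

Let $X_n$ be the set of points of order exactly $n$, and let $\mu(n)$ be its
Euler characteristic (with compact supports). Then
$\chi(X^\zeta)=\sum_{\zeta^n=1}\mu(n)$, the sum being taken over $n$. In
particular $\sum\mu(n)=3$, and
\begin{equation}\label{e:Q}
Q(z):=\prod_{\zeta}(1-\zeta z)^{\chi(X^\zeta)}=\prod_n(1-z^n)^{\mu(n)}
\end{equation}
is a polynomial of degree $q$.

Let $J$ be a compatible almost complex structure on the orbifold $X$. The
curves $C_i$ are automatically $J$-holomorphic. For an irreducible
$J$-holomorphic curve $C$ let $m_C$ be the order of its generic point; it
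divides the order of every point of $C$. Away from finitely many orbits, the
preimage of $C$ in $Y$ is an invariant cooriented submanifold of codimension
two. Since orbits have codimension four, it defines a class
$de\in H^2_{S^1}(Y;\Z)$. We call $d$ the \emph{degree} of $C$. The area of the
surface underlying $C$ is $m_CdV$, so $d>0$. Put
\[
\corb(C)=\sum_n\frac{\chi(C\cap X_n)}{n}.
\]

\begin{lem}\label{l:curves}
Let $C$ be an irreducible $J$-holomorphic curve of degree $d$ in $X$.
\begin{enumerate}
\item[(a)] The order of every point of $X\setminus C$ divides $d$.
\item[(b)] Any other irreducible curve $C'$, of degree $d'$, meets $C$, and
$dd'V\geq\sum_{x\in C\cap C'}1/n(x)$.
\item[(c)] $d(\kappa-d)V\leq\corb(C)$, with equality if and only if $C$ is an
embedded suborbifold.
\item[(d)] If $x_1,\ldots,x_k\in C$ are distinct, then
$\corb(C)\leq(2-k)/m_C+\sum_j1/n(x_j)$. In case of equality $\chi(C)=2$, and
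all other points of $C$ have order $m_C$.
\end{enumerate}
\end{lem}
\begin{proof}
The class $de$ vanishes on any orbit not lying over $C$. The second equivariant
cohomology of an orbit of order $n$ is $\Z/n$, generated by $e$. This proves
(a). Part (b) is positivity of intersections \cite[Theorem~3.2]{Ch1}: the
number $dd'V>0$ is the sum over $x\in C\cap C'$ of the local intersection
numbers in the charts, divided by $n(x)$.

For (c), suppose that the preimage of $C$ in the chart at $x$ has $r_x$
branches and delta invariant $\delta_x$. Let $\Sigma$ be the orbifold
normalization of $C$. The adjunction formula \cite[Theorem~3.1]{Ch1} reads
\[
d(\kappa-d)V=\corb(\Sigma)-\sum_x\frac{2\delta_x}{n(x)}
=\corb(C)-\sum_x\frac{2\delta_x-r_x+1}{n(x)} .
\]
The second equality holds because the points of $\Sigma$ over $x$ contribute
$r_x/n(x)$ to $\corb(\Sigma)$. We have $2\delta_x\geq r_x(r_x-1)$, and
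$\delta_x>0$ at a singular point. So $2\delta_x-r_x+1\geq0$, with equality
exactly at the smooth points.

Part (d) follows from $\chi(C)\leq2$ and from the identity
\[
\corb(C)=\frac{\chi(C)}{m_C}-\sum_{x\in C}\Big(\frac1{m_C}-\frac1{n(x)}\Big).
\qedhere
\]
\end{proof}

\subsection{Outline of the proof of $(2)\Rightarrow(3)$}

If $X$ were a weighted projective plane, then $1/Q(z)$ would be its Hilbert
series. We define a substitute $h(d)$ for the Hilbert function, using the
Riemann--Roch expression on a closed symplectic 4-manifold built from $X$. It
satisfies the linear recursion of order $q$ given by $Q$.
Theorems~\ref{t:taubes} and \ref{t:os} force it to vanish for $-\kappa<d<0$. If
$\kappa\geq q$, this determines $h$ completely.

The first positive $d$ with $h(d)\neq0$ then yields a curve $C$. It has to pass
through so many orbifold points that the adjunction inequality becomes an
equality. The preimage of $C$ in $Y$ is a 3-sphere, and it is the binding of an
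open book whose pages are transverse to the Reeb flow. Finally,
Theorem~\ref{t:GM} shows that the page is the interior of an ellipsoid in
$\C^2$, with a linear return map.

\section{Curves in the orbit space}\label{s:curve}

\subsection{The closed manifold}

We resolve $X$ as in \cite{Ch2}, keeping track of the almost complex structure.
Fix equivariant Darboux charts at the special points. By the symplectic
neighbourhood theorem, a neighbourhood of $C_i$ is a disk bundle in its normal
orbibundle, with the form $\omega|_{C_i}+\frac12d(r^2\eta)$. Here $r$ is the
radius and $\eta$ is a unitary connection form. We take $\eta$ trivial in the
fixed charts, and we take the identification to agree with these charts near
the special points. Choose a compatible $J$ which is standard near the special
points, and which near $C_i$ is induced by $\eta$ and a complex structure on
$C_i$. All these choices can be made $T$-invariant. This $J$ is fixed for the
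rest of the paper.

Away from the special points, the fibrewise $m_i$-th power identifies a
neighbourhood of $C_i$ in the space underlying $X$ with a disk bundle in an
ordinary line bundle with connection. In this way the complement of the special
points becomes a smooth manifold, and $J$ descends to a smooth almost complex
structure on it. Near $C_i$ replace $r^2$ in the formula for $\omega$ by
$g(r^2)$. Here $g'>0$ on $(0,\infty)$, $g(t)=\varepsilon t^{m_i}$ near $0$, and
$g(t)=t$ outside a small interval. The new form is smooth, symplectic and
compatible with $J$. In the chart at a special point the modifications take
place in the two coordinate lines separately, so they are consistent with each
other. They produce a flat K\"ahler metric near a smooth point or near an
isolated cyclic quotient singularity.

Now pass to the minimal resolution of these singularities, with a K\"ahler form
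for which the exceptional curves are small. We get a closed symplectic
4-manifold
\[
Z=W\cup\bigcup_{x\ {\rm special}}R_x
\]
with a compatible almost complex structure, again denoted by $J$. Here $W$ is
the complement of small cone neighbourhoods of the special points, and $R_x$ is
a ball or a linear plumbing of spheres of squares $\leq-2$. We have
$b_1(Z)=b_1(W)=0$ and $b_2^+(Z)=b_2(W)=1$. A $J$-holomorphic curve in $Z$ is
either exceptional or projects to a $J$-holomorphic curve in the orbifold $X$.

Let $d_i$ be the degree of $C_i$. By the ramification formula, the canonical
class $K$ of $Z$ restricts on $W$ to the rational class $-\kappa'e$, where
\[
\kappa'=\kappa+\sum_i(m_i-1)d_i .
\]

\subsection{The Hilbert function}

The bundle $\OO(d_i)$ restricts to the normal bundle of $C_i$, on which
$\Z/m_i$ acts faithfully. Hence $d_i$ is prime to $m_i$. By
Lemma~\ref{l:curves}(a), $m_i$ divides $d_j$ for $j\neq i$. For $d\in\Z$ define
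$\nu_i(d)\in\{0,\ldots,m_i-1\}$ by $\nu_i(d)d_i\equiv d\pmod{m_i}$, and put
\[
\ell(d)=d-\sum_i\nu_i(d)d_i .
\]
This integer is divisible by every $m_i$. Therefore $\OO(\ell(d))$ descends to
an ordinary line bundle $L_d$ on $W$. Define
\[
h(d)=\max\big\{1+\tfrac12L\cdot(L-K)\ :\ L\in H^2(Z;\Z),\ L|_W=c_1(L_d)\big\}.
\]
Such classes $L$ exist because $H^2(R_x;\Z)\to H^2(\partial R_x;\Z)$ is onto.
The maximum exists because the $R_x$ are negative definite.

\begin{prop}\label{p:h}
The function $h$ has the following properties.
\begin{enumerate}
\item[(a)] $h(0)=1$, and $h(d)=\sum_\zeta p_\zeta(d)\zeta^d$ for all $d\in\Z$.
The sum is over those $\zeta$ with $X^\zeta\neq\emptyset$, and $p_\zeta$ is a
polynomial of degree at most $\dim_\C X^\zeta$. The leading term of $p_1$ is
$\frac12Vd^2$.
\item[(b)] $h(d)\geq0$ for all $d$.
\item[(c)] If $d>-\kappa$ and $h(d)>0$, then there is a $J$-divisor of total
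degree $d$ in $X$ through any $h(d)-1$ nonspecial points. In particular
$d\geq0$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Splitting the intersection form over $\Q$ gives
\[
h(d)=1+\tfrac12V\,\ell(d)\big(\ell(d)+\kappa'\big)+\sum_x\epsilon_x(d).
\]
Here $\epsilon_x(d)$ is the maximum of $\frac12y\cdot(y-K)$ over the classes
$y\in H^2(R_x;\Z)$ which agree with $c_1(L_d)$ on $\partial R_x$. It depends
only on $\ell(d)$ modulo $n(x)$. If $x\in C_i$ then $m_i$ divides $n(x)$, and
otherwise $n(x)$ divides $d_i$. Hence $\epsilon_x$ has period $n(x)$.

Expanding the middle term, we get $\frac12Vd^2$ and constant multiples of
\[
d,\qquad d\,\nu_i(d),\qquad \nu_i(d),\qquad \nu_i(d)\nu_j(d).
\]
The function $\nu_i$ has period $m_i$, and $C_i\subset X^\zeta$ if
$\zeta^{m_i}=1$. The product $\nu_i\nu_j$ has period $n(x)$ for any
$x\in C_i\cap C_j$, and such a point exists by Lemma~\ref{l:curves}(b). Fourier
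expansion of these periodic functions gives the stated form of $h$.

For $d=0$ the class $y$ is dual to an integral combination
$\sum_{j=1}^ry_jE_j$ of the spheres in the chain. If $E_j^2=-b_j$, then
$K\cdot E_j=b_j-2$, and
\[
y\cdot(y-K)=-\sum_j(b_j-2)y_j(y_j+1)-y_1^2-y_r^2-\sum_{j<r}(y_j-y_{j+1})^2\leq0 .
\]
So $\epsilon_x(0)=0$ and $h(0)=1$.

(b) Since $b_1(Z)=0$ and $b_2^+(Z)=1$, we have $K^2=8+\sigma(Z)$. Twist the
canonical spin$^c$ structure of $Z$ by $L$. The result has Chern class
$\gamma=2L-K$, and
\[
8+4L\cdot(L-K)=\gamma^2-\sigma(Z)
=\big((\gamma|_W)^2-1\big)+\big((\gamma|_R)^2+b_2(R)\big),
\]
where $R=\bigcup R_x$. As $L$ varies, the spin$^c$ structure on $W$ stays fixed,
while on $R$ we obtain all spin$^c$ structures with the given boundary value.
By Theorem~\ref{t:os} for $N=-W$, the maximum of the second bracket is at least
$1-(\gamma|_W)^2$. Hence $h(d)\geq0$. (If there are no special points, take $R$
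to be a small ball.)

(c) Apply Theorem~\ref{t:taubes} to a class $L$ attaining the maximum. Given a
$J$-divisor in $Z$, discard its exceptional components, and replace each of the
others by $m_C$ times its image $C$ in $X$. Pairing with $e$ shows that a
divisor dual to $L$ yields a $J$-divisor of degree $\ell(d)$ in $X$. A divisor
dual to $K-L$ would yield one of degree
\[
-\kappa'-\ell(d)=-\kappa-d-\sum_i\big(m_i-1-\nu_i(d)\big)d_i<0,
\]
which is impossible. So the first case occurs, and we add $\sum\nu_i(d)C_i$ to
reach degree $d$.
\end{proof}

\begin{cor}\label{c:series}
If $\kappa\geq q$, then
\[
\kappa=q=\sum_nn\mu(n),\qquad \sum_{d\geq0}h(d)z^d=\frac1{Q(z)},\qquad
V=\prod_nn^{-\mu(n)} .
\]
Moreover, for $\zeta\neq1$ we have $\chi(X^\zeta)\leq2$, with equality only if
$X^\zeta$ contains a curve.
\end{cor}
\begin{proof}
Write $Q(z)=\sum_{j=0}^qQ_jz^j$, so that $Q_0=1$ and $Q_q\neq0$. By
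Lemma~\ref{l:smith} and Proposition~\ref{p:h}(a),
\[
\sum_{j=0}^qQ_j\,h(d-j)=0\qquad\text{for all }d\in\Z .
\]
By parts (b) and (c) of the proposition, $h(d)=0$ for $-\kappa<d<0$. If
$\kappa>q$, then $h$ has $q$ consecutive zeros and so vanishes identically,
contradicting $h(0)=1$. Thus $\kappa=q$. The recursion for $d\geq1$ now says
that $Q(z)\sum_{d\geq0}h(d)z^d=1$.

By Proposition~\ref{p:h}(a), the series behaves like $V(1-z)^{-3}$ near $z=1$,
and its pole at $\zeta^{-1}$ has order at most $\dim_\C X^\zeta+1$. Comparison
with \eqref{e:Q} gives the remaining claims.
\end{proof}

\subsection{The curve of least degree}

Assume that $\kappa\geq q$, and let $a$ be the least integer with
$\mu(a)\neq0$. Then $1/Q(z)=1+\mu(a)z^a+\cdots$, so $h(a)=\mu(a)$. By
Proposition~\ref{p:h}(b) this number is positive. By Proposition~\ref{p:h}(c)
there is a $J$-divisor of degree $a$, and hence an irreducible curve of degree
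at most $a$.

\begin{prop}\label{p:curve}
Under these assumptions $Q(z)=(1-z^a)(1-z^b)(1-z^c)$, where $a\leq b\leq c$ and
$\gcd(a,b,c)=1$. Every irreducible $J$-holomorphic curve $C$ of degree at most
$a$ has degree exactly $a$, and is an embedded orbifold sphere. It contains two
distinct points of orders $b$ and $c$, and all its other points have order
$m_C$.
\end{prop}
\begin{proof}
Let $d\leq a$ be the degree of $C$. By Lemma~\ref{l:curves}(a),
\begin{equation}\label{e:contains}
X_n\subset C\qquad\text{for all }n>d .
\end{equation}

\smallskip
{\bf Step I:} \emph{$\mu$ is nonnegative.} Suppose that $\mu(m)<0$. Then $m>a$,
so $X_m\subset C$. The set $X_m$ is infinite, so $C$ is an isotropy curve with
$m_C=m$. Points of $C$ have order at least $m$, and the other points have order
at most $d$. Therefore
\[
1=\chi(X\setminus C)=\sum_{n\leq d}\mu(n),
\]
which forces $d=a$ and $\mu(a)=1$.

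Let $mp_1,\ldots,mp_k$ be the orders of the special points on $C$, where
$p_j\geq2$. Then $\mu(m)=2-k$, so $k\geq3$. Corollary~\ref{c:series} gives
\[
\kappa-a=m\Big(2-k+\sum p_j\Big),\qquad V^{-1}=am^2\prod p_j .
\]
Since $C$ is embedded, Lemma~\ref{l:curves}(c) becomes
\[
\frac{2-k+\sum p_j}{\prod p_j}=2-k+\sum\frac1{p_j} .
\]
The left side is positive and the right side is at most $2-k/2$, so $k=3$. The
equation then reads $(p_1-1)(p_2-1)(p_3-1)=0$, a contradiction.

As $\sum\mu(n)=3$, the polynomial $Q$ has the stated form, and
\[
\kappa=a+b+c,\qquad V=\frac1{abc}.
\]
A common factor of $a,b,c$ would give some $\zeta\neq1$ with
$\chi(X^\zeta)=3$, which Corollary~\ref{c:series} excludes. Below we use that
$X_n$ has at least $\mu(n)$ points.

\smallskip
{\bf Step II:} \emph{$d=a$.} Suppose that $d<a$. By \eqref{e:contains}, $C$
contains three distinct points of orders $a,b,c$, and so $m_C=1$. Parts (c) and
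(d) of Lemma~\ref{l:curves} give
\[
\frac{a+b+c-1}{abc}\leq\frac{d(\kappa-d)}{abc}\leq\frac1a+\frac1b+\frac1c-1 .
\]
This means that $(a-1)(b-1)(c-1)\leq0$, which is impossible since $a>d\geq1$.

\smallskip
{\bf Step III:} \emph{$C$ contains distinct points $x,x'$ with $n(x)\geq b$ and
$n(x')\geq c$.} If $a<b$, this follows from \eqref{e:contains}. If $a=b=1$, take
for $x'$ a point of order $c$ (any point of $C$ if $c=1$), and for $x$ any other
point of $C$.

If $a=b>1$, then $a$ does not divide $c$. In particular $c>a$, so $C$ contains
a point $x'$ of order $c$. For a primitive $a$-th root of unity $\zeta$ we have
$\chi(X^\zeta)=2$, so $X^\zeta$ contains a curve by Corollary~\ref{c:series}.
This curve meets $C$ in a point $x$. The order of $x$ is a multiple of $a=b$,
and therefore $x\neq x'$.

\smallskip
Applying Lemma~\ref{l:curves}(c) and (d) once more, we obtain
\[
\frac1b+\frac1c=a(\kappa-a)V\leq\corb(C)\leq\frac1{n(x)}+\frac1{n(x')}
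\leq\frac1b+\frac1c .
\]
So equality holds throughout, and the equality cases of the lemma give the
remaining assertions.
\end{proof}

\section{Besse forms}\label{s:besse}

\subsection{The compactifying divisor}

The following is an equivariant version of the Gromov--McDuff theorem on
manifolds which are standard at infinity. For cyclic groups acting freely near
the boundary, compare \cite{Ch1}. We need the statement without this
restriction.

\begin{prop}\label{p:page}
Let a compact Lie group $G$ act on $\C^2$ by diagonal unitary matrices, and let
$U=\{\pi(b|z_2|^2+c|z_3|^2)<1\}$. Let $M$ be a connected exact symplectic
4-manifold with a symplectic $G$-action. Suppose that the complement of a
compact subset of $M$ is identified, equivariantly and symplectically, with a
collar of the end of $U$, and that this is the only end of $M$. Then there is
an equivariant symplectomorphism $M\to U$ which is the identity on a smaller
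collar.
\end{prop}
\begin{proof}
Choose a round disk $D\subset\C$ with $\overline U\subset D\times D$. Identify
$D$ with $S^2\setminus\{\infty\}$, preserving rotations and the area form
$\sigma$. Replacing $U\subset S^2\times S^2$ by $M$, we get a closed symplectic
$G$-manifold $(\overline M,\Omega)$. It contains the compactifying divisor
\[
S=(S^2\times\{\infty\})\cup(\{\infty\}\times S^2),
\]
and $\Omega$ is exact on the complement of $S$. Choose an invariant compatible
almost complex structure which is the product structure on
$(S^2\times\Delta)\cup(\Delta\times S^2)$, for a small round disk $\Delta$
about $\infty$.

Theorem~\ref{t:GM} gives two fibrations of $\overline M$. Recording where the
two fibres through a point meet $S$, we obtain an equivariant diffeomorphism
\[
\Phi=(p_1,p_2)\colon\overline M\to S^2\times S^2
\]
which is the identity on $S$. The form $p_i^*\sigma$ is positive on every
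complex line not tangent to a fibre of $p_i$. Hence the pull-back by $\Phi$ of
the product form $\Omega_0=\sigma_z+\sigma_w$ is tame.

We now make $\Phi$ the identity near $S$. On $S^2\times\Delta$ we have
$p_2(z,w)=w$, and the fibres of $p_1$ are graphs $z=f(w)$ of holomorphic maps.
The symmetric statement holds on $\Delta\times S^2$, so $\Phi$ is the identity
on $\Delta\times\Delta$. Let $\varrho\colon\Delta\to\Delta$ be a smooth,
monotone radial map which is constant near $\infty$ and is the identity near
$\partial\Delta$. On $S^2\times\Delta$ replace $p_1$ by
$p_1'(z,w)=p_1(z,\varrho(w))$, and modify $p_2$ in the same way on
$\Delta\times S^2$. The result is an equivariant diffeomorphism $\Phi'$ which
is the identity near $S$.

We claim that the forms $\Omega_t'=(1-t)\Omega+t\,\Phi'^*\Omega_0$ are
symplectic for $0\leq t\leq1$. Outside the two modified regions they are tame.
On $S^2\times\Delta$ we have
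\[
\tfrac12(\Omega_t')^2=(1-t)\,\sigma_z\wedge\sigma_w
+t\,p_1'^*\sigma\wedge\sigma_w+t(1-t)\,\sigma_z\wedge p_1'^*\sigma .
\]
The first two products are positive. The third is nonnegative, because the
fibres of $p_1'$ are graphs of the maps $f\circ\varrho$, which have nonnegative
Jacobian. The other region is symmetric, and the claim follows.

The forms $\Omega_t'$ agree near $S$, and $\overline M\setminus S\cong\R^4$ has
$H^2_c=0$. So Moser's argument applies, with an invariant compactly supported
primitive. Extending by the identity, we obtain an equivariant
symplectomorphism
\[
\Psi\colon M\cup(\C^2\setminus U)\to\C^2
\]
which is the identity outside a compact set.

It remains to shrink this set. Let $N\subset\C^2$ be the exterior of a closed
ellipsoid slightly smaller than $U$, regarded also as a subset of the domain of
$\Psi$. For $s\geq1$ the maps $\psi_s(x)=s^{-1}\Psi(sx)$ are equivariant
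symplectic embeddings $N\to\C^2$. They are the identity outside a fixed ball,
and $\psi_s$ is the inclusion for large $s$. Since $N$ is simply connected,
this isotopy is generated by Hamiltonians on $\psi_s(N)$. We normalize these to
vanish at infinity, which makes them invariant. Cutting them off invariantly
near the inner boundary gives an equivariant Hamiltonian isotopy of $\C^2$. The
composition of $\Psi$ with its final map is the identity on a neighbourhood of
$\C^2\setminus U$, as required.
\end{proof}

\subsection{Recognizing the ellipsoid}

\begin{prop}\label{p:ellipsoid}
Suppose that $\kappa\geq q$, and that a curve $C$ as in
Proposition~\ref{p:curve} is $T$-invariant. Then there is a strict
contactomorphism from $(Y,\alpha)$ to $E=E(a,b,c)$ which carries the action of
$T$ to an action by diagonal unitary matrices.
\end{prop}
\begin{proof}
Let $B\subset Y$ be the preimage of $C$, a $T$-invariant contact submanifold,
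and write $m=m_C$. The Reeb flow makes $B$ a Seifert fibred space over $S^2$
with at most two exceptional fibres, of multiplicities $b/m$ and $c/m$. The
normalized connection form is $m\alpha$, and the base has area $maV=m/(bc)$. So
the Euler number has absolute value $m^2/(bc)$, and $B$ is a lens space with
\[
|H_1(B;\Z)|=\frac{m^2}{bc}\cdot\frac bm\cdot\frac cm=1 .
\]
Thus $B\cong S^3$.

Smooth torus actions on $S^3$ are linear (see \cite{Or}). Hence $B$ can be
identified with $B_0=E\cap\{z_1=0\}$ so that $T$ acts diagonally and the Reeb
flows agree. The forms $\alpha$ and $\lambda$ on $B_0$ differ by a basic form,
so $\int\alpha\wedge d\alpha=\int\lambda\wedge d\lambda$. They therefore induce
the same orientation, and the segment between them consists of contact forms.
By Lemma~\ref{l:moser} we may assume that $\alpha=\lambda$ on $B_0$.

The submanifold $B$ is the transverse zero set of an invariant section of a
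$T$-equivariant line bundle. Since $H^2_T(Y;\Z)=H^2(BT;\Z)$, this bundle is
$Y\times\C$, with $T$ acting on $\C$ by a character $\rho$. So $B$ is cut out
by a function $F\colon Y\to\C$ with $F(gy)=\rho(g)F(y)$. On the Reeb circle
$\rho$ has weight $\deg C=a$. Let $T$ act on the coordinate $z_1$ by $\rho$.
The symplectic normal bundles of $B\subset Y$ and $B_0\subset E$ are then
equivariantly isomorphic. An equivariant identification of tubular
neighbourhoods can thus be chosen to match $\alpha,d\alpha$ with
$\lambda,d\lambda$ at all points of $B$. By Lemma~\ref{l:moser} it can be
corrected to a strict contactomorphism of smaller neighbourhoods.

Consider $\theta=F/|F|\colon Y\setminus B\to S^1$. On a punctured neighbourhood
of $B$, the quotient of $\theta$ by $z_1/|z_1|$ is $T$-invariant and has degree
zero on the meridian. It therefore has an invariant logarithm. Cutting this off,
we arrange that $\theta=z_1/|z_1|$ near $B$, with $\theta$ still equivariant.

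The hypersurface $M=\theta^{-1}(1)$ is transverse to the Reeb flow and is
invariant under $G=\ker\rho$. It carries the exact symplectic form $d\alpha$,
and so it has no closed components. Having a single end, it is connected. The
corresponding hypersurface $\{z_1>0\}\subset E$ projects diffeomorphically onto
the domain $U$ of Proposition~\ref{p:page}, and $\lambda$ restricts on it to
the standard form of $\C^2$. The ends of $M$ and $U$ are already identified.
Hence there is a $G$-equivariant symplectomorphism $\Psi\colon M\to U$ which is
the identity on the end. As $H^1_c(M;\R)=0$, we have
$\Psi^*\lambda-\alpha|_M=du$ for a unique compactly supported function $u$,
which is then $G$-invariant.

Let $\varphi_t$ and $\varphi^0_t$ be the Reeb flows of $Y$ and $E$. The map
$(t,x)\mapsto\varphi_t(x)$ identifies $Y\setminus B$ with
$(S^1\times M)/(\Z/a)$, where $\Z/a=G\cap S^1$, and it pulls $\alpha$ back to
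$dt+\alpha|_M$. The same holds for $E\setminus B_0$. Consequently
\[
\varphi_t(x)\longmapsto\varphi^0_{t-u(x)}\big(\Psi(x)\big),\qquad x\in M,
\]
is a well defined strict contactomorphism $Y\setminus B\to E\setminus B_0$. It
is $T$-equivariant, since $T$ is generated by $G$ and $S^1$. Near $B$ it agrees
with the identification chosen above, so it extends over $B$.
\end{proof}

\subsection{The standard contact structure}

The next statement says that the mean Euler characteristic $q/(2\kappa)$ of a
Besse form on the standard sphere equals $\frac12$; compare \cite{GK,KvK}.

\begin{prop}\label{p:mec}
If $(Y,\ker\alpha)$ is contactomorphic to $(S^5,\xst)$, then $\kappa=q$.
\end{prop}
\begin{proof}
We may regard $(Y,\alpha)$ as the boundary of a star-shaped domain in $\C^3$.
We use the following facts about its positive $S^1$-equivariant symplectic
homology $CH_*$ over $\Q$; see \cite{GG,GH}.
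\begin{itemize}
\item $CH_k=\Q$ for $k=4,6,8,\ldots$, and $CH_k=0$ otherwise.
\item $CH_*$ is the direct limit of its action-filtered versions, and the groups
of adjacent action windows are related by long exact sequences.
\item If the ends of a bounded window are not periods, then its group is
unchanged by small perturbations of the form. For a nondegenerate perturbation
it is the homology of a complex generated by the good orbits in the window,
graded by the Conley--Zehnder index.
\end{itemize}

Let $t$ be a period of $\alpha$, let $\zeta=e^{2\pi it}$, and let $H(t)$ be the
group of a small window about $t$. Fix a Morse function $f$ on the orbifold
$X$. For small $\delta>0$, the closed Reeb orbits of $(1+\delta f)\alpha$ in
this window are nondegenerate, and correspond to the critical points $x$ of $f$
in $X^\zeta$. Their mean indices tend to $2\kappa t$ as $\delta\to0$. So the
dimension of $H(t)$ is bounded independently of $t$, and $H(t)$ is supported in
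the degrees $k$ with $|k-2\kappa t|\leq3$.

The linearized return map $P$ of the orbit over $x$ is the product of the
action of $\zeta$ and a short linear Hamiltonian flow generated by the Hessian
of $f$. The sign of $\det(1-P)$ shows that the Conley--Zehnder index has the
parity of the Morse index of $f|_{X^\zeta}$ at $x$. The orbit is bad when this
parity differs from that of the underlying simple orbit. This happens exactly
when a generator of the isotropy group of $x$ reverses the orientation of the
negative space of the Hessian of $f|_{X^\zeta}$. These are precisely the
critical points which do not contribute to the rational homology of $X^\zeta$.
Therefore
\[
\chi(H(t))=\chi(X^\zeta).
\]

The groups $H(t)$ form the first page of a spectral sequence converging to
$CH_*$. Since $CH_*$ is nonzero in arbitrarily high degrees, $\kappa>0$. The
first page then has uniformly bounded dimension in each degree. Comparing Euler
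characteristics in the degrees up to $2\kappa N$ gives
\[
\kappa N=\sum_{0<t\leq N}\chi(H(t))+O(1)=qN+O(1)
\]
as the integer $N$ tends to infinity. Hence $\kappa=q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Proposition~\ref{p:mec} gives $(1)\Rightarrow(2)$. Assume (2), and take
$T=S^1$, which acts trivially on $X$. We have seen that there is an irreducible
curve of degree at most $a$. Propositions~\ref{p:curve} and \ref{p:ellipsoid}
apply to it and give (3). Finally, radial projection from an ellipsoid to the
round sphere is a contactomorphism, so $(3)\Rightarrow(1)$.
\end{proof}

\section{Tori of Reeb type}\label{s:tori}

For a larger torus the only missing ingredient is an invariant curve.

\begin{prop}\label{p:inv}
If $\kappa\geq q$, then $X$ contains a $T$-invariant irreducible
$J$-holomorphic curve of degree $a$.
\end{prop}
\begin{proof}
By Proposition~\ref{p:ellipsoid} for the Reeb circle, $X$ is the orbit space of
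$E(a,b,c)$. In particular all orders are at most $c$. Since
$a^2V=a/(bc)\leq1/c$, Lemma~\ref{l:curves}(b) shows that two distinct
irreducible curves of degree $a$ have at most one point in common. As $J$ is
$T$-invariant, it is enough to find such a curve which contains a $T$-invariant
set with at least two points. By Proposition~\ref{p:curve}, every $J$-divisor
of degree $a$ is irreducible. The fixed point set of $T$ in $X$ has Euler
characteristic $3$, so it has at least three points.

\smallskip
{\bf Case I:} $a<b$. Every curve of degree $a$ contains the invariant set
$X_b\cup X_c$, which has at least two points.

\smallskip
{\bf Case II:} $a=b<c$. The unique point $x'$ of order $c$ is fixed by $T$, lies
on every curve of degree $a$, and is the only special point. Since $h(a)=2$,
Proposition~\ref{p:h}(c) gives a curve of degree $a$ through a fixed point
different from $x'$.

\smallskip
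{\bf Case III:} $a=b=c=1$. There are no special points and $h(1)=3$, so there
is a curve of degree $1$ through two fixed points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main2}]
Let $T$ be a torus of Reeb type for $(S^5,\xst)$; we may assume that it acts
effectively. Transversality is an open condition, so some circle in $T$ has a
generator $v$ transverse to $\xst$. The form $\alpha$ defined by
$\ker\alpha=\xst$ and $\alpha(v)=1$ is $T$-invariant and has Reeb field $v$. It
is therefore Besse. Propositions~\ref{p:mec}, \ref{p:inv} and
\ref{p:ellipsoid}, followed by radial projection, prove the first statement.

Now let $\beta$ be a K-contact form for $\xst$. The closure of its Reeb flow in
the isometry group is a torus of Reeb type. By the first statement we may assume
that the flow is $z_j\mapsto e^{2\pi ia_jt}z_j$. Since it is transverse to
$\xst$, the $a_j$ are nonzero and have the same sign. After complex conjugation,
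if necessary, they are positive. A contact form is determined by its kernel and
its Reeb field, so radial projection identifies $\beta$ with the form $\lambda$
on $E(a_1,a_2,a_3)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M. Bhupal and A. I. Stipsicz, \emph{Weighted homogeneous
singularities and rational homology disk smoothings}, Amer. J. Math. 133
(2011).

\bibitem{Ch1} W. Chen, \emph{Orbifold adjunction formula and symplectic
cobordisms between lens spaces}, Geom. Topol. 8 (2004).

\bibitem{Ch2} W. Chen, \emph{Resolving symplectic orbifolds with applications
to finite group actions}, J. G\"okova Geom. Topol. 12 (2018).

\bibitem{CGM} D. Cristofaro-Gardiner and M. Mazzucchelli, \emph{The action
spectrum characterizes closed contact 3-manifolds all of whose Reeb orbits are
closed}, Comment. Math. Helv. 95 (2020).

\bibitem{GG} V. L. Ginzburg and B. Z. G\"urel, \emph{Lusternik--Schnirelmann
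theory and closed Reeb orbits}, Math. Z. 295 (2020).

\bibitem{GGM} V. L. Ginzburg, B. Z. G\"urel and M. Mazzucchelli, \emph{On the
spectral characterization of Besse and Zoll Reeb flows}, Ann. Inst. H.
Poincar\'e C 38 (2021).

\bibitem{GK} V. L. Ginzburg and E. Kerman, \emph{Homological resonances for
Hamiltonian diffeomorphisms and Reeb flows}, Int. Math. Res. Not. (2010).

\bibitem{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic
manifolds}, Invent. Math. 82 (1985).

\bibitem{GH} J. Gutt and M. Hutchings, \emph{Symplectic capacities from
positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. 18
(2018).

\bibitem{JPP} W. Jo, J. Park and K. Park, \emph{Algebraic Montgomery--Yang
problem and smooth obstructions}, arXiv preprint (2024).

\bibitem{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex
projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).

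\bibitem{Ko} J. Koll\'ar, \emph{Is there a topological Bogomolov--Miyaoka--Yau
inequality?}, Pure Appl. Math. Q. 4 (2008).

\bibitem{KvK} M. Kwon and O. van Koert, \emph{Brieskorn manifolds in contact
topology}, Bull. Lond. Math. Soc. 48 (2016).

\bibitem{LZ} C. Li and Z. Zhou, \emph{K\"ahler compactification of $\C^n$ and
Reeb dynamics}, arXiv preprint (2024).

\bibitem{LL} T.-J. Li and A. Liu, \emph{Symplectic structure on ruled surfaces
and a generalized adjunction formula}, Math. Res. Lett. 2 (1995).

\bibitem{LN} T.-J. Li and S. Ning, \emph{Symplectic log Kodaira dimension
$-\infty$, Hirzebruch--Jung strings and weighted projective planes}, preprint.

\bibitem{MR} M. Mazzucchelli and M. Radeschi, \emph{On the structure of Besse
convex contact spheres}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem{M} D. McDuff, \emph{The structure of rational and ruled symplectic
4-manifolds}, J. Amer. Math. Soc. 3 (1990).

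\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and
symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{McL} M. McLean, \emph{Reeb orbits and the minimal discrepancy of an
isolated singularity}, Invent. Math. 204 (2016).

\bibitem{Or} P. Orlik, \emph{Seifert manifolds}, Lecture Notes in Math. 291,
Springer, 1972.

\bibitem{OS1} P. Ozsv\'ath and Z. Szab\'o, \emph{Absolutely graded Floer
homologies and intersection forms for four-manifolds with boundary}, Adv. Math.
173 (2003).

\bibitem{OS2} P. Ozsv\'ath and Z. Szab\'o, \emph{On the Floer homology of
plumbed three-manifolds}, Geom. Topol. 7 (2003).

\bibitem{Ta} C. H. Taubes, \emph{SW $\Rightarrow$ Gr: from the Seiberg--Witten
equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).

\bibitem{Wa} A. W. Wadsley, \emph{Geodesic foliations by circles}, J.
Differential Geom. 10 (1975).

\end{thebibliography}

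\end{document}
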